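\documentclass[11pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newcommand{\G}{\mathbf{G}}
\newcommand{\Levi}{\mathbf{L}}
\newcommand{\Para}{\mathbf{P}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\br}{\operatorname{br}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\GU}{\operatorname{GU}}
\newcommand{\C}{\operatorname{C}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
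\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}

\title{Weil representations and the source of the Jordan decomposition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Bonnaf\'e--Rouquier equivalence becomes an isomorphism of source algebras when the Levi subgroup is extended by an explicit Heisenberg group. This determines the source of the equivalence for all groups, blocks and non-defining primes: it is given by a Weil representation of a product of unitary groups. We also determine how the Rickard complex of the equivalence depends on the parabolic subgroup, and we give a version which includes diagonal and field automorphisms.
\end{abstract}

\maketitle

\section*{Introduction}

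\subsection*{Jordan decomposition of blocks}
Let $\G$ be a connected reductive group in characteristic $p$, defined over $\FF_q$ with Frobenius endomorphism $F$, and let $(\G^*,F^*)$ be its dual. Let $\ell\neq p$ be a prime and $(\OO,K,k)$ a sufficiently large $\ell$-modular system. Let $\Para=\Levi\ltimes\U$ be a parabolic subgroup with $F$-stable Levi complement. We put $G=\G^F$ and $L=\Levi^F$. For a semisimple $\ell'$-element $s\in(\Levi^*)^{F^*}$ we consider the conditions
\begin{equation}\label{weak}
\C^\circ_{\G^*}(s)\subseteq\Levi^*,
\end{equation}
\begin{equation}\label{strong}
\C^\circ_{\G^*}(s)\,\C_{\G^*}(s)^{F^*}\subseteq\Levi^*.
\end{equation}
Let $\Y_\U$ be the Deligne--Lusztig variety, let $e_s^G$ and $e_s^L$ be the Brou\'e--Michel idempotents, and put
$$C_\U=G\Gamma_c(\Y_\U,\OO)e_s^L,\qquad M=H_c^{\dim\Y_\U}(\Y_\U,\OO)e_s^L.$$
Under \eqref{strong}, the bimodule $M$ induces a Morita equivalence and the complex $C_\U$ a splendid Rickard equivalence between $\OO Ge_s^G$ and $\OO Le_s^L$. These are theorems of Bonnaf\'e--Rouquier \cite{BR} and Bonnaf\'e--Dat--Rouquier \cite{BDR}. Ruhstorfer \cite{Ru} lifted the Morita equivalence to extensions by automorphisms and to normalizers of $\ell$-subgroups.

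The finest of the usual invariants of a block is its source algebra. It determines, for instance, the sources of the simple modules and the generalized decomposition numbers with their signs. The Jordan decomposition does not preserve source algebras, even for $\GL_2(q)$. We determine the correction that is needed.

\subsection*{Source algebras and Weil representations}
The endomorphism $F$ permutes the non-zero weights of $\operatorname{Z}(\Levi)^\circ$ on $\Lie(\G)$. Call an orbit \emph{symmetric} if it is stable under negation. To a symmetric orbit of length $2m$ we attach a homomorphism $L\to\GU_n(q^m)$, where $n$ is the dimension of the corresponding weight spaces. Let $V$ be the sum of these unitary spaces and $H$ the product of their Heisenberg groups. The $p$-group $H$ depends only on $(\G,\Levi,F)$. The group
$$J=H\rtimes L$$
has a Heisenberg--Weil lattice $\omega$ over $\OO$. Tensoring with $\omega$ identifies the $\OO Le_s^L$-modules with the $\OO J\hat e_s$-modules, for a central idempotent $\hat e_s$ of $\OO J$.

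\begin{theo}[see Theorem \ref{main}]\label{A}
Assume \eqref{strong}. Then $M\otimes_\OO\omega^\vee$ induces a splendid Morita equivalence between $\OO Ge_s^G$ and $\OO J\hat e_s$. In particular, corresponding blocks of $G$ and of $H\rtimes L$ have isomorphic source algebras.
\end{theo}

At the level of source algebras, the Jordan decomposition is therefore Fong's reduction for the normal $\ell'$-subgroup $H$ of $J$. No assumption is made on $q$, on $\ell\neq p$ or on the defect groups.

For an $\ell$-subgroup $D$ of $L$, the lattice $\Res_D\omega$ is an endopermutation lattice. Up to isomorphism it has a unique indecomposable summand $\omega_D$ with vertex $D$. As usual, $\varepsilon_\G$ denotes $(-1)$ raised to the $\FF_q$-rank of $\G$.

\begin{theo}[see Theorem \ref{source} and Corollary \ref{signs}]\label{B}
Assume \eqref{strong}, and let $c$ be a block of $\OO Le_s^L$ with defect group $D$.
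\begin{enumerate}[label=(\alph*)]
\item The bimodule $Mc$ has vertex $\Delta D$ and source $\omega_D$. The class of $\omega_D$ in the Dade group has order at most $2$.
\item If $\ell$ is odd, then $Mc$ has trivial source if and only if
$$\varepsilon_{\C^\circ_\G(x)}\,\varepsilon_{\C^\circ_\Levi(x)}=\varepsilon_\G\,\varepsilon_\Levi\quad\text{for all }x\in D.$$
\item If $\ell$ and the order of $q$ modulo $\ell$ are both odd, then $M$ itself induces a splendid Morita equivalence.
\end{enumerate}
\end{theo}

\subsection*{The choice of the parabolic subgroup}
The bimodule $M$ is independent of $\Para$ by \cite[Theorem 7.2]{BDR}. For the complex $C_\U$, a sufficient condition for independence over $k$ is given in \cite[Corollary 3.4]{Ru}, and the general case is left open there.

\begin{theo}[see Theorem \ref{independence}]\label{Cth}
Assume \eqref{weak}. There is an explicit representation $R_\U$ of $\Levi$ such that the homotopy type of $C_\U\otimes_\OO G\Gamma_c(R_\U,\OO)^\vee$ is independent of $\Para$. The complex $C_\U$ itself can depend on $\Para$, even up to a shift.
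\end{theo}

We also show that, block by block, Ruhstorfer's condition is necessary as well as sufficient.

\subsection*{Automorphisms}
Let $\G\hookrightarrow\tilde\G$ be a regular embedding. Suppose that $F=F_0^n$ for a Frobenius endomorphism $F_0$ of $\tilde\G$ which stabilizes $\G$, $\Levi$ and $e_s^L$. Take $\Levi^*$ dual to $\Levi$ with respect to $F_0$. Let the cyclic group $A$ of order $n$ act through $F_0$, and put $\tilde G=\tilde\G^F$ and $\tilde L=(\Levi\operatorname{Z}(\tilde\G))^F$.

\begin{theo}[see Corollary \ref{field}]\label{D}
Assume \eqref{strong}. There is a Heisenberg group $H'$ of order prime to $\ell$ such that $\OO[\tilde G\rtimes A]e_s^G$ is splendidly Morita equivalent to a sum of blocks of $H'\rtimes(\tilde L\rtimes A)$. The equivalence is the composite of Ruhstorfer's equivalence with Fong's reduction for $H'$.
\end{theo}

Here $\ell$ is allowed to divide $n$.

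\subsection*{Method and earlier work}
Every Brauer quotient of $C_\U$ has its cohomology in a single degree. We construct a product of Hermitian hypersurfaces and an affine space, with an action of $J$, for which the same degrees occur. The tensor product of $C_\U$ with the dual of the resulting complex is then homotopy equivalent to a single $\ell$-permutation module.

The concentration of the Brauer quotients is due to \cite{BR,BDR}. Together with Rickard's endosplit resolutions \cite[Section 7]{Ri96}, it already implies that the source of $M$ is some endopermutation module, and we do not claim this as new. The use of dimension functions to study endopermutation modules and invertible complexes comes from Bouc--Yal\c{c}\i n \cite{BY} and Miller \cite{Mi}. The realization of G\'erardin's Weil representations \cite{Ge} in the cohomology of Hermitian hypersurfaces can be found in Imai--Tsushima \cite{IT}. The group $J$ is modelled on the groups occurring in Yu's construction of supercuspidal representations \cite{Yu}. For cyclic defect groups, the endopermutation invariants of blocks of groups of Lie type are the subject of a series of papers begun by Hiss and Lassueur \cite{HL,HL4}. What is new here is the model $H\rtimes L$ and the uniform determination of the source for arbitrary defect groups.

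Our results have two limitations. They say nothing about isolated elements $s$, for which \eqref{weak} forces $\Levi=\G$. Also, they do not prove a new case of the local-global counting conjectures which motivate \cite{Ru}.

\section{Pure complexes of $\ell$-permutation modules}

\subsection{Notation}
Modules are finitely generated, and $\otimes$ means $\otimes_\OO$. We write $X^\vee$ for the contragredient of a lattice or of a complex of lattices, and $\simeq$ for homotopy equivalence. We regard an $\OO G$-$\OO J$-bimodule as an $\OO[G\times J]$-module by $(g,j)m=gmj^{-1}$. For a common subgroup $Q$ of $G$ and $J$ we put $\Delta Q=\{(x,x)\mid x\in Q\}$. A Morita equivalence is \emph{splendid} if it is induced by an $\ell$-permutation bimodule. By a theorem of Scott and Puig, splendidly Morita equivalent blocks have isomorphic source algebras, see \cite[Section 9.7]{Li}.

Let $\Gamma$ be a finite group and $Q$ an $\ell$-subgroup. On $\ell$-permutation $\OO\Gamma$-modules, the Brauer functor $\Br_Q$ commutes with tensor products and duals. We will use the following results of Brou\'e \cite{Br}. If $X$ is an indecomposable $\ell$-permutation module, then $\Br_Q(X)\neq0$ if and only if $Q$ lies in a vertex of $X$. If $Q$ is a vertex of $X$, then $\Br_Q(X)$ is an indecomposable projective $k[\operatorname{N}_\Gamma(Q)/Q]$-module. In this case $X$ is a summand of an $\ell$-permutation module $X'$ if and only if $\Br_Q(X)$ is a summand of $\Br_Q(X')$.

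\subsection{Purity}

\begin{definition}
Let $f$ be an integer-valued function on the $\ell$-subgroups of $\Gamma$. A bounded complex $C$ of $\ell$-permutation $\OO\Gamma$-modules is \emph{$f$-pure} if $H^i(\Br_Q(C))=0$ for every $\ell$-subgroup $Q$ and every $i\neq f(Q)$.
\end{definition}

If $C$ is $f$-pure, then $k\otimes C=\Br_1(C)$ has cohomology in at most one degree. Hence $C$ splits as a complex of $\OO$-modules, and its only cohomology is the lattice $\mathcal{H}(C):=H^{f(1)}(C)$. If moreover $C'$ is $f'$-pure, then $C^\vee$ is $(-f)$-pure and $C\otimes C'$ is $(f+f')$-pure. The functor $\mathcal H$ commutes with both operations.

Purity is preserved by pullback along any homomorphism $\pi:\Gamma'\to\Gamma$, because $\Br_Q(\pi^*C)=\Br_{\pi(Q)}(C)$ as complexes of vector spaces. We usually omit $\pi$ from the notation, both for complexes and for functions.

The following lemma is essentially known; compare \cite[Lemma A.3]{BDR}, \cite[Section 7]{Ri96} and \cite[Lemma 3.3]{Ru}.

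\begin{lemma}\label{collapse}
\begin{enumerate}[label=(\alph*)]
\item If $C$ is $0$-pure, then $\mathcal H(C)$ is an $\ell$-permutation module and $C\simeq\mathcal H(C)$.
\item For fixed $f$, the functor $\mathcal H$ is fully faithful on the homotopy category of $f$-pure complexes.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) After removing contractible summands, we may assume that no differential has an invertible component between indecomposable summands. Suppose that $C^i\neq0$ for some $i>0$. Let $Q$ have maximal order among the vertices of the indecomposable summands of $\bigoplus_{i>0}C^i$. Let $m>0$ be maximal with $\Br_Q(C^m)\neq0$. Then $C^m$ has an indecomposable summand $X$ with vertex $Q$, and by purity $\Br_Q(C^{m-1})\to\Br_Q(C^m)$ is surjective.

The module $\Br_Q(X)$ is projective with simple head. So there is an indecomposable summand $X'$ of $C^{m-1}$ such that the component $u:X'\to X$ of the differential induces a split surjection $\Br_Q(X')\to\Br_Q(X)$. By Brou\'e's theorem $X'\cong X$. Since $\End_{\OO\Gamma}(X)$ is local and $\Br_Q(u)$ is not nilpotent, $u$ is invertible. This is a contradiction. The same argument for $C^\vee$ shows that $C^i=0$ for $i<0$.

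(b) If $C$ and $C'$ are $f$-pure, then $C^\vee\otimes C'\simeq\Hom_\OO(\mathcal H(C),\mathcal H(C'))$ by (a). Take $\Gamma$-fixed points and then $H^0$.
\end{proof}

\subsection{Complexes attached to varieties}
Let $\Gamma$ act on a quasi-projective variety $\X$ over the algebraic closure of a finite field of characteristic different from $\ell$. Rickard \cite{Ri94} and Rouquier \cite{Ro} attach to $\X$ a bounded complex $G\Gamma_c(\X,\OO)$ of $\ell$-permutation modules which computes $H_c^\bullet(\X,\OO)$ and satisfies
\begin{equation}\label{fixed}
\Br_Q(G\Gamma_c(\X,\OO))\simeq G\Gamma_c(\X^Q,k).
\end{equation}
For a representation $W$ of $\Gamma$ over such a field we put
$$\delta_W(Q)=\dim W^Q,\qquad \mathbb{A}(W)=G\Gamma_c(W,\OO),$$
where $W$ is regarded as an affine space. By \eqref{fixed}, the complex $\mathbb A(W)$ is $2\delta_W$-pure. Automorphisms act trivially on the top cohomology of an irreducible variety, so $\mathcal H(\mathbb A(W))$ is the trivial module $\OO$.

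\section{Heisenberg groups and Weil lattices}

\subsection{Unitary spaces}
Let $r$ be a power of a prime different from $\ell$. An \emph{$r$-unitary space} is a finite-dimensional $\overline{\FF}_r$-vector space $V$ with a non-degenerate biadditive form $B$ such that $B(av,bw)=ab^rB(v,w)$ for all scalars $a,b$. Apply the Lang--Steinberg theorem to the endomorphism $g\mapsto{}^t(g^{(r)})^{-1}$ of $\GL_n$, where $g^{(r)}$ is the matrix of $r$-th powers of the entries of $g$. It gives coordinates in which
$$B(v,w)=\sum_{i=1}^nv_iw_i^r.$$
The isometry group of $B$ is therefore $\GU_n(r)$.

Consider the variety
$$\X(V)=\{(x,z)\in V\times\overline{\FF}_r\mid z^r+z=B(x,x)\}$$
and the set $H(V)$ of its points with coordinates in $\FF_{r^2}$. The formula
$$(v,a)\cdot(x,z)=(x+v,\;z+a+B(x,v))$$
makes $H(V)$ a group, the \emph{Heisenberg group} of $V$, and defines an action of it on $\X(V)$. Letting isometries act on the first coordinate, we obtain an action of $H(V)\rtimes\GU_n(r)$ on $\X(V)$. The subgroup $Z=\{(0,a)\mid a^r+a=0\}$ is central in this semidirect product. Fix a non-trivial character $\psi:Z\to\OO^\times$, with idempotent $e_\psi\in\OO Z$.

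The commutator of $(v,a)$ and $(w,b)$ is $(0,B(w,v)-B(w,v)^r)$. For fixed $v\neq0$ it takes every value in $Z$. Since $|H(V)/Z|=r^{2n}$ and $|H(V)|$ is prime to $\ell$, it follows that $\OO H(V)e_\psi$ is a matrix algebra of degree $r^n$ over $\OO$.

\begin{lemma}\label{hermitian}
The space $e_\psi H_c^i(\X(V),k)$ is zero for $i\neq n$ and has dimension $r^n$ for $i=n$.
\end{lemma}

\begin{proof}
The isogeny $z\mapsto z^r+z$ of the additive group and the character $\psi$ define a non-trivial Artin--Schreier sheaf $\mathcal L$ of rank one over $k$. The space in question is the cohomology with compact support of the pullback of $\mathcal L$ under $x\mapsto\sum x_i^{r+1}$. By the K\"unneth formula it suffices to treat $n=1$; the case $n=0$ is clear. For $n=1$, the pullback is a lisse sheaf of rank one on the affine line with Swan conductor $r+1$ at infinity. So $H_c^0=H_c^2=0$, and the Grothendieck--Ogg--Shafarevich formula gives $\dim H_c^1=r$.
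\end{proof}

\subsection{The Weil lattice}\label{weil}
Let $L$ be a finite group. A \emph{unitary $L$-module} is a direct sum $V=\bigoplus_iV_i$, where $V_i$ is an $r_i$-unitary space on which $L$ acts by isometries, and the $r_i$ are powers of one prime different from $\ell$. Put
$$H=\prod_iH(V_i),\qquad J=H\rtimes L.$$
Choose a character $\psi_i$ as above for each $i$, and put $e_\psi=\prod_ie_{\psi_i}$ and
$$E=\bigotimes_ie_{\psi_i}G\Gamma_c(\X(V_i),\OO).$$
This is a complex of $\ell$-permutation $\OO J$-modules.

\begin{proposition}\label{weilprop}
The complex $E$ is $\delta_V$-pure, and none of its Brauer quotients is acyclic. The lattice $\omega:=\mathcal H(E)$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Its rank is prime to $\ell$. The action on $\omega$ and the projection $J\to L$ induce an isomorphism $\OO Je_\psi\cong\End_\OO(\omega)\otimes\OO L$.
\item Both $\omega\otimes\omega^\vee$ and $\omega\otimes\omega$ are $\ell$-permutation modules, and all their Brauer quotients are non-zero.
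\item An $\ell$-element $x\in L$ has trace $(-1)^{\dim V-\dim V^x}\prod_ir_i^{\dim V_i^x}$ on $\omega$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Sylow's theorem every $\ell$-subgroup of $J$ is conjugate to a subgroup $Q$ of $L$. The decomposition $V_i=V_i^Q\oplus[V_i,Q]$ is orthogonal on both sides. Hence $V_i^Q$ is an $r_i$-unitary space, and $\X(V_i)^Q=\X(V_i^Q)$. By \eqref{fixed} and Lemma \ref{hermitian}, the cohomology of $\Br_Q(E)$ lies in degree $\delta_V(Q)$ and has dimension $\prod_ir_i^{\dim V_i^Q}$. This proves the first assertion.

For $Q=1$ we see that the rank of $\omega$ is the degree of the matrix algebra $\OO He_\psi$. Thus $\OO He_\psi\cong\End_\OO(\omega)$. The map in (a) is a homomorphism of crossed products of $L$ which is bijective on the identity components, so it is an isomorphism.

Part (b) follows from Lemma \ref{collapse}(a), applied to the $0$-pure complexes $E\otimes E^\vee$ and $E\otimes E\otimes\mathbb A(V)^\vee$.

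The trace of $x$ on an $\ell$-permutation module $X$ is $\dim\Br_{\langle x\rangle}(X)$. So $(-1)^{\dim V}$ times the trace of $x$ on $\omega$ is the Euler characteristic of $\Br_{\langle x\rangle}(E)$. This gives (c).
\end{proof}

We call $\omega$ the \emph{Weil lattice} of $V$. For a central idempotent $e$ of $\OO L$, let $\hat e\in\OO Je_\psi$ be the idempotent corresponding to $1\otimes e$. By (a), the functor $\Hom_{\OO H}(\omega,-)$ is an equivalence from $\OO J\hat e$-modules to $\OO Le$-modules. This is Fong's reduction.

Let $D$ be an $\ell$-subgroup of $L$. By (b), $\Res_D\omega$ is an endopermutation lattice with an indecomposable summand of vertex $D$. This summand is unique up to isomorphism \cite{Da}, and we denote it by $\omega_D$. Again by (b), its class in the Dade group of $\OO D$ has order at most $2$.

\begin{proposition}\label{trivial}
Let $\ell$ be odd. Then $\omega_D\cong\OO$ if and only if $\dim V^x\equiv\dim V\pmod2$ for all $x\in D$.
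\end{proposition}

\begin{proof}
If $\omega_D\cong\OO$, then $\Res_D\omega$ is a summand of $\Res_D(\omega\otimes\omega^\vee)$ and so is a permutation module. Its character is non-negative, and Proposition \ref{weilprop}(c) gives the congruences.

Conversely, assume the congruences. The Brauer character $\chi$ of $\Res_DV$ is an ordinary character of $D$. The scalar product of $\chi-\chi(1)1_D$ with $\Ind_{\langle x\rangle}^D1$ is even for all $x\in D$. Let $\theta\neq1_D$ be an irreducible character and $\bar\theta$ the sum of its distinct Galois conjugates. By Artin's induction theorem, $|D|\bar\theta$ is an integral combination of the characters $\Ind_{\langle x\rangle}^D1$. As $|D|$ is odd, $\langle\chi,\bar\theta\rangle$ is even.

Galois conjugate representations have the same function $\delta$. Hence, on the subgroups of $D$, we have $\delta_V=a+2\delta_S$ for the constant $a=\dim V^D$ and some representation $S$ of $D$. The complex $(\Res_DE\otimes\mathbb A(S)^\vee)[a]$ is then $0$-pure. By Lemma \ref{collapse}(a), $\Res_D\omega$ is a permutation module, so $\omega_D\cong\OO$.
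\end{proof}

\section{Deligne--Lusztig varieties and their local dimensions}

\subsection{Purity of the Deligne--Lusztig complex}\label{DL}
In this subsection $\G$ may be disconnected. Let $\Para=\Levi\ltimes\U$ be a parabolic subgroup with $F$-stable Levi complement, and let
$$\Y_\U^\G=\{g\U\in\G/\U\mid g^{-1}F(g)\in\U F(\U)\}.$$
This $(G\times L)$-variety has dimension $\dim\U-\dim(\U\cap F(\U))$.

Call a central idempotent $e$ of $\OO L$ or $kL$ \emph{regular} if it is a sum of Brou\'e--Michel idempotents $e_t$ of $(\Levi^\circ)^F$ with $\C^\circ_{(\G^\circ)^*}(t)\subseteq(\Levi^\circ)^*$. For connected $\G$, condition \eqref{weak} says that $e_s^L$ is regular. We use the following known facts, in which $Q$ is an $\ell$-subgroup of $L$ and $e$ is regular. They are also collected in \cite[Section 2]{Ru}.
\begin{enumerate}[label=(DL\arabic*),leftmargin=4em]
\item Up to homotopy, the terms of $G\Gamma_c(\Y_\U^\G,\OO)$ are relatively $\Delta L$-projective \cite[Corollary 3.8]{BDR}.
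\item We have $\Br_{\Delta Q}(G\Gamma_c(\Y_\U^\G,\OO))\simeq G\Gamma_c(\Y^{\C_\G(Q)}_{\C_\U(Q)},k)$ \cite[Proposition 3.4 and Remark 3.5]{BDR}.
\item The idempotent $\br_Q(e)$ is regular for the Levi subgroup $\C_\Levi(Q)$ of $\C_\G(Q)$ \cite[Proposition 4.11 and Theorem 4.14]{BDR}.
\item We have $H_c^i(\Y_\U^\G,k)e=0$ for $i\neq\dim\Y_\U^\G$ \cite[Theorem 11.7]{BR}.
\end{enumerate}
The disconnected case of (DL4) follows from the connected case, since $\Y_\U^\G$ is a disjoint union of left translates of $\Y_\U^{\G^\circ}$.

Consider the $\Levi$-module
$$W_\U=\Lie(\U)/\Lie(\U\cap F(\U)),$$
and put $d_\U=\delta_{W_\U}$. We also view $d_\U$ as a function on the $\ell$-subgroups of $G\times L$, through the second projection.

\begin{proposition}\label{DLpure}
Let $e$ be regular and $C=G\Gamma_c(\Y_\U^\G,\OO)e$. Then $C$ is $d_\U$-pure. Moreover, $\Br_P(C)\simeq0$ unless $P$ is conjugate to a subgroup of $\Delta L$.
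\end{proposition}

\begin{proof}
The last assertion follows from (DL1). Let $Q$ be an $\ell$-subgroup of $L$. By (DL2)--(DL4), the cohomology of $\Br_{\Delta Q}(C)$ lies in degree
$$\dim\Y^{\C_\G(Q)}_{\C_\U(Q)}=\dim\C_\U(Q)-\dim\C_{\U\cap F(\U)}(Q).$$
Since $|Q|$ is prime to $p$, taking $Q$-fixed points is exact and commutes with taking Lie algebras. So this degree is $d_\U(Q)$.
\end{proof}

The next proposition is the mechanism behind Theorems \ref{A}, \ref{B} and \ref{D}.

\begin{proposition}\label{mechanism}
Let $e$ be regular, $C=G\Gamma_c(\Y_\U^\G,\OO)e$ and $M=\mathcal H(C)$. Let $V$ be a unitary $L$-module, with groups $H$, $J$ and Weil lattice $\omega$. Suppose that
$$d_\U=\delta_V+2\delta_R-2\delta_S$$
for representations $R$ and $S$ of $L$. Put $N=M\otimes\omega^\vee$, an $\OO[G\times J]$-module.
\begin{enumerate}[label=(\alph*)]
\item $N$ is a relatively $\Delta L$-projective $\ell$-permutation module. For an $\ell$-subgroup $Q$ of $L$, we have $\Br_{\Delta Q}(N)\neq0$ if and only if $\Br_{\Delta Q}(C)$ is not acyclic.
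\item If $M$ induces a Morita equivalence between $\OO Le$ and a sum of blocks $\OO Ge'$, then $N$ induces a splendid Morita equivalence between $\OO J\hat e$ and $\OO Ge'$.
\item Every indecomposable summand of $M$ has a vertex of the form $\Delta Q$, with source $\omega_Q$.
\end{enumerate}
The same statements hold when $e$ is replaced by a block of $\OO Le$.
\end{proposition}

\begin{proof}
(a) By Propositions \ref{weilprop} and \ref{DLpure}, the complex
$$C\otimes E^\vee\otimes\mathbb A(R)^\vee\otimes\mathbb A(S)$$
of $\OO[G\times J]$-modules is $0$-pure, and its cohomology is $N$. By Lemma \ref{collapse}(a), $N$ is an $\ell$-permutation module homotopy equivalent to this complex. The last three factors have no acyclic Brauer quotients. So for an $\ell$-subgroup $P$ of $G\times L$, we have $\Br_P(N)\neq0$ exactly when $\Br_P(C)$ is not acyclic. Every $\ell$-subgroup of $G\times J$ is conjugate to such a $P$, and (a) follows from Proposition \ref{DLpure}.

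(b) For an $\OO J$-module $X$ we have natural isomorphisms
$$N\otimes_{\OO J}X\cong(M\otimes\omega^\vee\otimes X)_J\cong M\otimes_{\OO L}\Hom_{\OO H}(\omega,X),$$
because invariants and coinvariants of $H$ agree. So the functor defined by $N$ is a composite of two equivalences. It is splendid by (a).

(c) We restrict all modules to $G\times L$. Let $M'$ be an indecomposable summand of $M$. By (a), $X=M'\otimes\omega^\vee$ is an $\ell$-permutation module, and by the proof of (a) it is relatively $\Delta L$-projective. The rank of $\omega$ is invertible, so $\OO$ is a summand of $\omega^\vee\otimes\omega$. Hence $M'$ is a summand of $X'\otimes\omega$ for some indecomposable summand $X'$ of $X$.

Let $\Delta Q$ be a vertex of $X'$. Then $M'$ is a summand of
$$\Ind_{\Delta Q}^{G\times L}(\OO)\otimes\omega\cong\Ind_{\Delta Q}^{G\times L}(\Res_Q\omega).$$
On the other hand, $X'$ is a summand of $M'\otimes\omega^\vee$, so it is projective relative to a vertex of $M'$. Therefore $\Delta Q$ is a vertex of $M'$. It follows that some indecomposable summand of $\Res_Q\omega$ with vertex $Q$ is a source of $M'$. This summand is $\omega_Q$.

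The arguments use only Proposition \ref{DLpure}, whose conclusion passes to direct summands of $C$. This gives the final assertion.
\end{proof}

\subsection{The unitary module of a Levi subgroup}\label{levi}
Now let $\G$ be connected. For a rational matrix representation $\rho$ of an $F$-stable closed subgroup of $\G$, let ${}^\phi\rho$ be its Galois conjugate. It is the rational representation characterized by
\begin{equation}\label{twist}
{}^\phi\rho(F(g))=\rho(g)^{(q)}.
\end{equation}
In particular $\phi$ acts, with finite order, on the character group of every $F$-stable torus.

Fix an $F$-stable maximal torus $\T$ of $\Levi$. Then $\phi$ permutes the roots of $\G$ and those of $\Levi$, and $F$ maps the root subgroup of $\alpha$ to that of $\phi\alpha$. Let $\Sigma$ be the set of non-zero weights of $\operatorname{Z}(\Levi)^\circ$ on $\Lie(\G)$. For $\beta\in\Sigma$, the weight space $\Lie(\G)_\beta$ is an $\Levi$-module, whose $\T$-weights are the roots restricting to $\beta$. Let $V_\beta$ be its semisimplification. A semisimple $\Levi$-module is determined by its formal character, so
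\begin{equation}\label{isos}
V_{\phi\beta}\cong{}^\phi V_\beta,\qquad V_{-\beta}\cong V_\beta^*.
\end{equation}

Let $\Omega$ be an orbit of $\langle\phi,-1\rangle$ on $\Sigma$. Choose $\beta\in\Omega$ and put $V_\Omega=V_\beta$. There are two cases. Either $\Omega$ is a single $\phi$-orbit, in which case it is \emph{symmetric}, or it is the union of two $\phi$-orbits exchanged by $-1$.

Suppose that $\Omega$ is symmetric. Then $|\Omega|=2m$ is even and $\phi^m\beta=-\beta$. Let $\rho$ be a matrix representation of $\Levi$ on $V_\Omega$. By \eqref{twist} and \eqref{isos} there is an invertible matrix $b$ such that
$${}^t\rho(l)\,b\,\rho(l)^{(q^m)}=b\quad\text{for all }l\in L.$$
With Gram matrix $b$, the space $V_\Omega$ is $q^m$-unitary and $L$ acts on it by isometries. We thus obtain a unitary $L$-module
$$V=\bigoplus_{\Omega\text{ symmetric}}V_\Omega.$$
Its construction does not involve $\ell$, $s$ or $\Para$.

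Let $\Sigma^+\subseteq\Sigma$ be the set of weights on $\Lie(\U)$, so that $\Sigma$ is the disjoint union of $\Sigma^+$ and $-\Sigma^+$. Put
$$n_\Omega(\U)=|\{\beta\in\Omega\cap\Sigma^+\mid\phi^{-1}\beta\notin\Sigma^+\}|,\qquad R_\U=\bigoplus_\Omega V_\Omega^{\oplus\lfloor n_\Omega(\U)/2\rfloor}.$$

\begin{lemma}\label{parity}
The integer $n_\Omega(\U)$ is odd if and only if $\Omega$ is symmetric. Consequently $d_\U=\delta_V+2\delta_{R_\U}$ on the $\ell$-subgroups of $L$.
\end{lemma}

\begin{proof}
Arrange each $\phi$-orbit in a cycle, and mark its elements with $+$ or $-$ according to whether they lie in $\Sigma^+$. Then $n_\Omega(\U)$ is the number of steps from $-$ to $+$ in $\Omega$. In any cycle there are as many steps from $-$ to $+$ as from $+$ to $-$.

If $\Omega$ is not symmetric, it consists of two cycles with opposite marks. They contribute equally, so $n_\Omega(\U)$ is even. If $\Omega$ is symmetric of size $2m$, the $m$ steps from $\beta$ to $-\beta$ contain an odd number $u$ of sign changes. The other $m$ steps also contain $u$ sign changes, so $n_\Omega(\U)=u$.

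The group $\U\cap F(\U)$ is the product of the root subgroups contained in both factors. So $W_\U$ is the sum of the spaces $\Lie(\G)_\beta$ with $\beta\in\Sigma^+\setminus\phi\Sigma^+$. Let $Q$ be an $\ell$-subgroup of $L$. As $Q$ is a $p'$-group fixed pointwise by $F$, the relations \eqref{twist} and \eqref{isos} show that $\dim\Lie(\G)_\beta^Q=\dim V_\Omega^Q$ for all $\beta\in\Omega$. Hence $d_\U=\sum_\Omega n_\Omega(\U)\,\delta_{V_\Omega}$, and the formula follows.
\end{proof}

\section{The source of the Jordan decomposition}

In this section $\G$ is connected, and $C_\U$ and $M$ are as in the introduction. We take the unitary module $V$ of Section \ref{levi}, with its groups $H$ and $J$ and its Weil lattice $\omega$. We write $\hat e_s$ for the idempotent of $\OO J$ attached to $e_s^L$.

\subsection{The splendid Morita equivalence}

\begin{theorem}\label{main}
Assume \eqref{weak}. Then $M\otimes\omega^\vee$ is a relatively $\Delta L$-projective $\ell$-permutation $\OO[G\times J]$-module. If \eqref{strong} holds, it induces a splendid Morita equivalence between $\OO Ge_s^G$ and $\OO J\hat e_s$.
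\end{theorem}

\begin{proof}
By Lemma \ref{parity}, Proposition \ref{mechanism} applies with $R=R_\U$ and $S=0$. Under \eqref{strong}, the hypothesis of part (b) of that proposition holds by \cite[Theorem 7.7]{BDR}; see \cite[Section 2.10]{Ru} for this case of that theorem.
\end{proof}

\subsection{Vertices and sources}

\begin{lemma}\label{support}
Assume \eqref{strong}. Let $c$ be a block of $\OO Le_s^L$ and $Q$ an $\ell$-subgroup of $L$. Then $\Br_{\Delta Q}(C_\U c)$ is acyclic if and only if $\br_Q(c)=0$.
\end{lemma}

\begin{proof}
The idempotent $\br_Q(c)$ acts as the identity on $\Br_{\Delta Q}(C_\U c)$, which gives one implication. For the other, recall that $C_\U c$ induces a splendid Rickard equivalence. By \cite[Theorem 4.1]{Ri96} (see also the proof of \cite[Theorem 1.3]{Ru}), the complex $\Br_{\Delta Q}(C_\U c)$ is, up to homotopy, a bounded complex of projective $k\C_G(Q)$-modules, and its endomorphism complex is homotopy equivalent to $k\C_L(Q)\br_Q(c)$. An acyclic bounded complex of projective modules is contractible. So acyclicity forces $\br_Q(c)=0$.
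\end{proof}

\begin{theorem}\label{source}
Assume \eqref{strong}, and let $c$ be a block of $\OO Le_s^L$ with defect group $D$. Then $Mc$ has vertex $\Delta D$ and source $\omega_D$.
\end{theorem}

\begin{proof}
The bimodule $Mc$ induces a Morita equivalence between two blocks, so it is indecomposable. By Proposition \ref{mechanism}(a) and Lemma \ref{support}, an $\ell$-subgroup $Q$ of $L$ satisfies $\Br_{\Delta Q}(Mc\otimes\omega^\vee)\neq0$ if and only if it is conjugate to a subgroup of $D$.

In the proof of Proposition \ref{mechanism}(c) for $M'=Mc$ we may therefore take $Q\subseteq D$. That proof shows that $Mc$ has vertex $\Delta Q$ and source $\omega_Q$. So $Mc\otimes\omega^\vee$ is relatively $\Delta Q$-projective as a $(G\times L)$-module. Its Brauer quotient at $\Delta D$ is non-zero, and hence $Q=D$.
\end{proof}

\begin{corollary}\label{signs}
In the situation of Theorem \ref{source}, let $\ell$ be odd.
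\begin{enumerate}[label=(\alph*)]
\item $Mc$ has trivial source if and only if $\varepsilon_{\C^\circ_\G(x)}\varepsilon_{\C^\circ_\Levi(x)}=\varepsilon_\G\varepsilon_\Levi$ for all $x\in D$.
\item This condition holds if $-q^{|\Omega|/2}$ has even order modulo $\ell$ for every symmetric orbit $\Omega$. In particular, it holds if $q$ has odd order modulo $\ell$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a) We use the standard identity $(-1)^{\dim\Y_\U}=\varepsilon_\G\varepsilon_\Levi$, both in $\G$ and in $\C^\circ_\G(x)$. With Lemma \ref{parity} it gives
$$(-1)^{\dim V^x}=(-1)^{d_\U(\langle x\rangle)}=\varepsilon_{\C^\circ_\G(x)}\varepsilon_{\C^\circ_\Levi(x)}$$
for every $x\in D$. Now apply Theorem \ref{source} and Proposition \ref{trivial}.

(b) The eigenvalues of an element of $\GU_n(r)$, with their multiplicities, are permuted by $\zeta\mapsto\zeta^{-r}$. If $-r$ has even order modulo $\ell$, every orbit of this map on the non-trivial $\ell$-power roots of unity has even length. Hence $\dim V-\dim V^x$ is even for all $x\in D$. Finally, if $q$ has odd order modulo $\ell$, then $-q^m$ has even order for every $m$.
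\end{proof}

\begin{example}
Let $G=\GL_{ad}(q)$, and let $s$ be an $\ell'$-element with centralizer $\GL_a(q^d)$. Thus $\Levi\cong(\GL_a)^d$ and $L=\GL_a(q^d)$. We have $\Sigma=\{\epsilon_i-\epsilon_j\mid i\neq j\in\mathbb Z/d\}$ with $\phi\epsilon_i=\epsilon_{i+1}$.

If $d$ is odd there is no symmetric orbit. Then $J=L$, and $M$ is splendid for every $\ell$, including $\ell=2$.

If $d$ is even there is one symmetric orbit, given by $j-i=d/2$. With $r=q^{d/2}$ and $X$ the natural module of $L$ over $\overline\FF_q$, the module $V$ is the semisimplification of $\Hom(X^{(r)},X)$. Let $\ell$ be odd and $D\neq1$. Then the source of $Mc$ is non-trivial if and only if the order of $r$ modulo $\ell$ is congruent to $2$ modulo $4$.

Indeed, in the other cases $-r$ has even order and Corollary \ref{signs}(b) applies. Suppose that $r$ has order $2f$ with $f$ odd. By \cite{FS}, $D$ is a Sylow $\ell$-subgroup of a standard subgroup $\GL_{wf}(r^2)$ of $L$, with $w\geq1$. So $D$ contains an element $x$ of order $\ell$ with exactly $f$ eigenvalues different from $1$. These eigenvalues form one orbit under $\zeta\mapsto\zeta^{r^2}$, and this orbit is disjoint from its $r$-th power. Hence $\dim V^x=(a-f)^2\not\equiv a^2\pmod2$, and Proposition \ref{trivial} applies.
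\end{example}

\subsection{Dependence on the parabolic subgroup}

\begin{theorem}\label{independence}
Let $\Levi\ltimes\U$ and $\Levi\ltimes\U'$ be parabolic subgroups of $\G$.
\begin{enumerate}[label=(\alph*)]
\item If \eqref{weak} holds, then $C_\U\otimes\mathbb A(R_\U)^\vee\simeq C_{\U'}\otimes\mathbb A(R_{\U'})^\vee$ as complexes of $\OO[G\times L]$-modules.
\item Assume \eqref{strong}, let $c$ be a block of $\OO Le_s^L$ with defect group $D$, and let $n\in\mathbb Z$. Then $C_\U c\simeq C_{\U'}c\,[n]$ if and only if
$$\sum_\Omega\bigl(n_\Omega(\U')-n_\Omega(\U)\bigr)\dim V_\Omega^Q=n\quad\text{for all subgroups }Q\text{ of }D.$$
\end{enumerate}
\end{theorem}

\begin{proof}
(a) Both complexes are $\delta_V$-pure by Lemma \ref{parity}. Their cohomology modules are isomorphic by \cite[Theorem 7.2]{BDR}. Apply Lemma \ref{collapse}(b).

(b) The sum equals $d_{\U'}(Q)-d_\U(Q)$. By Proposition \ref{DLpure} and Lemma \ref{support}, the Brauer quotients of $C_\U c$ and of $C_{\U'}c$ have non-zero cohomology exactly at the conjugates of the subgroups of $\Delta D$. Comparing the degrees of this cohomology shows that the condition is necessary. If it holds, then $C_\U c$ and $C_{\U'}c\,[n]$ are both $d_\U$-pure, and we conclude as in (a).
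\end{proof}

\begin{example}
Let $G=\GL_4(2)$ and $\ell=3$. Let $\Levi$ be a Coxeter torus, so that $L\cong\FF_{16}^\times$, and let $s$ have order $5$. Then $s$ is a regular element and \eqref{strong} holds. The idempotent $e_s^L$ is a block with defect group $D$ of order $3$.

Index the characters $\epsilon_i$ by $\mathbb Z/4$, so that $\epsilon_i(t)=t^{2^i}$ for $t\in L$. There are two orbits: the orbit $\Omega_1$ of $\epsilon_0-\epsilon_1$ and the symmetric orbit $\Omega_2$ of $\epsilon_0-\epsilon_2$. The group $D$ acts non-trivially on the line $V_{\Omega_1}$ and trivially on the line $V_{\Omega_2}$.

Let $\U$ and $\U'$ correspond to the orderings $(0,1,2,3)$ and $(0,2,1,3)$ of the indices. The pair $(n_{\Omega_1},n_{\Omega_2})$ is $(2,1)$ for $\U$ and $(4,1)$ for $\U'$. Thus
$$d_\U(1)=3,\qquad d_{\U'}(1)=5,\qquad d_\U(D)=d_{\U'}(D)=1.$$
By Theorem \ref{independence}(b), $C_\U$ is not homotopy equivalent to any shift of $C_{\U'}$. This completes the proof of Theorem \ref{Cth}.
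\end{example}

\section{Disconnected groups and automorphisms}

\subsection{An auxiliary characteristic}
We return to the setting of Section \ref{DL}, where $\G$ may be disconnected. Proposition \ref{mechanism} does not require $V$ to have the same characteristic as $\G$, and we now use this freedom. We enlarge $K$ when necessary.

\begin{theorem}\label{disconnected}
There is a unitary $L$-module $V$ such that the conclusions of Proposition \ref{mechanism} hold for every regular idempotent $e$ of $\OO L$.
\end{theorem}

\begin{proof}
By Brauer's theorem on the surjectivity of the decomposition map, there are ordinary characters $\xi_+$ and $\xi_-$ of $L$ such that the Brauer character of $W_\U$ is the restriction of $\xi_+-\xi_-$ to the $p$-regular elements. By Dirichlet's theorem there is a prime $r$ with $r\equiv-1\pmod{\ell|L|}$. As $r$ does not divide $|L|$, there are $\overline\FF_rL$-modules $V$ and $S$ with Brauer characters $\xi_++\xi_-$ and $\xi_-$.

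We have $l^r=l^{-1}$ for all $l\in L$. So the Frobenius twist $V^{(r)}$ and the dual $V^*$ have the same Brauer character, and they are isomorphic. Such an isomorphism makes $V$ an $r$-unitary space on which $L$ acts by isometries.

The dimension of the fixed space of an $\ell$-subgroup is determined by the Brauer character, both in characteristic $p$ and in characteristic $r$. Hence $d_\U=\delta_V-2\delta_S$, and Proposition \ref{mechanism} applies.
\end{proof}

\subsection{Diagonal and field automorphisms}
We take the notation introduced before Theorem \ref{D}.

\begin{corollary}\label{field}
Assume \eqref{strong}. Let $\tilde M$ be the bimodule constructed in \cite[Section 5.3]{Ru}, which induces a Morita equivalence between $\OO[\tilde G\rtimes A]e_s^G$ and $\OO[\tilde L\rtimes A]e_s^L$. There is a unitary $(\tilde L\rtimes A)$-module, with Heisenberg group $H'$ and Weil lattice $\omega'$, such that $\tilde M\otimes(\omega')^\vee$ induces a splendid Morita equivalence between $\OO[\tilde G\rtimes A]e_s^G$ and a sum of blocks of $H'\rtimes(\tilde L\rtimes A)$. Every indecomposable summand of $\tilde M$ has an endopermutation source whose class in the Dade group has order at most $2$.
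\end{corollary}

\begin{proof}
We recall the construction of $\tilde M$ from \cite[Sections 5.2 and 5.3]{Ru}, which is based on Digne's restriction of scalars. Let $\tau$ be the cyclic shift of $\tilde\G^n$, and put $\tilde\Levi=\Levi\operatorname{Z}(\tilde\G)$. Consider
$$\hat\G=\tilde\G^n\rtimes\langle\tau\rangle,\qquad\hat\Levi=\tilde\Levi^n\rtimes\langle\tau\rangle,$$
with Frobenius endomorphism $\tau F_0$. Projection to the first factor identifies their groups of fixed points with $\tilde G\rtimes A$ and $\tilde L\rtimes A$. The group $\hat\Levi\ltimes\U^n$ is a parabolic subgroup of $\hat\G$, and
$$\tilde M=H_c^{\dim\Y}(\Y,\OO)e_s^L\qquad\text{for }\Y=\Y^{\hat\G}_{\U^n}.$$
It induces a Morita equivalence by \cite[Lemma 3.2]{Ru}.

It remains to check that $e_s^L$ is regular for $(\hat\G,\hat\Levi)$. It is a sum of idempotents $e_{\tilde s}^{\tilde L}$ for $\ell'$-elements $\tilde s$ lying over $s$, and each of these satisfies $\C^\circ_{\tilde\G^*}(\tilde s)\subseteq\tilde\Levi^*$. By \cite[Corollary 5.5]{Ru}, the idempotent $e_{\tilde s}^{\tilde L}$ is the Brou\'e--Michel idempotent of an element of $(\tilde\Levi^*)^n$ whose components are images of $\tilde s$ under powers of $F_0^*$. Since $\tilde\Levi^*$ is $F_0^*$-stable, the connected centralizer of this element lies in $(\tilde\Levi^*)^n$. So $e_s^L$ is regular. The corollary now follows from Theorem \ref{disconnected} and Proposition \ref{weilprop}(b).
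\end{proof}

\end{document}
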